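\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{construction}[subsection]{Construction}

\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\fib}{fib}
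\DeclareMathOperator{\dlog}{dlog}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Sph}{\mathbb S}
\newcommand{\LL}{\mathbb L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}

\title[On the Hesselholt--Madsen theorem]{On the Hesselholt--Madsen theorem\\ in all dimensions and at all heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For odd $p$, Hesselholt and Madsen expressed the logarithmic $\TR$ of a $p$-adic discrete valuation ring in terms of the de Rham--Witt complex and a Bott element. We prove their theorem at every prime, for every log regular ring whose boundary contains the special fiber. The main step is a $v_1$-periodicity theorem in the Beilinson--Lichtenbaum range, which we deduce from the Segal conjecture by passing to tame covers. The argument works at all chromatic heights: it gives $v_{h+1}$-periodicity in the same range for $\BP\langle h\rangle$ with log poles along $p,v_1,\dots,v_h$. We also compute the mod $(p,v_1,\dots,v_h)$ syntomic cohomology of this ``fraction field''. It is free of rank $2^h(p^{h+1}+3)$ over $\F_p[v_{h+1}]$.
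\end{abstract}

\maketitle

\section{Introduction}
Logarithmic topological Hochschild homology grew out of one computation. Let $V$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ with perfect residue field. Suppose that $p$ is odd and that the fraction field $K$ contains $\mu_{p^r}$. Hesselholt and Madsen \cite[Theorem C]{HM03} proved that there is an isomorphism of pro-abelian groups
\begin{equation}\label{eq:hm}
W_\bullet\Omega^*_{(V,V\cap K^\times)}\otimes \mathrm{Sym}_{\Z/p^r}(\mu_{p^r})\xrightarrow{\ \cong\ }\TR^\bullet_*(V|K;\Z/p^r),
\end{equation}
and deduced the Lichtenbaum--Quillen conjecture for $K$. They later extended \eqref{eq:hm} to smooth $V$-algebras \cite{HM04}.

Rognes \cite{Rog09} defined $\THH$ for arbitrary log rings, and Rognes--Sagave--Schlichtkrull \cite{RSS26} constructed cyclotomic structures for log ring spectra. Lundemo \cite{Lun25} showed that this theory recovers $\THH(V|K)$, and that its residue sequences match the localization sequences of $K$-theory. It is therefore the right setting in which to ask how far \eqref{eq:hm} extends, both to singular reduction and to ring spectra.

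In this paper we extend it in both directions by a single argument. The rest of the introduction states the results and describes that argument. The prime $p$ is arbitrary throughout.

\subsection{Log regular rings}
A monoid $P$ is \emph{toric} if it is fine and saturated with $P^{\rm gp}$ torsion-free. By a \emph{log regular ring} we mean a Noetherian, $p$-torsion-free $\Z_{(p)}$-algebra $A$, together with a map $\alpha\colon P\to(A,\cdot)$ from a toric monoid, whose associated log scheme is log regular in the sense of Kato \cite{Kat94}. Its $p$-complete $\TR^n$ has a motivic filtration, recalled in Section \ref{subsec:motfil}. We write $\cW_n(i)[2i]$ for the graded pieces, so that $H^j(\cW_n(i))$ contributes to $\TR^n_{2i-j}$. These groups vanish for $j>i$.

\begin{thmalpha}\label{thm:A}
Let $(A,P)$ be a log regular ring such that $\alpha(m)\in pA$ for some $m\in P$.
\begin{enumerate}
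\item The map $v_1\colon H^j(\cW_\bullet(i)/p)\to H^j(\cW_\bullet(i+p-1)/p)$ is a pro-isomorphism for all $j\le i$.
\item If $A$ is a $\Z[\zeta_{p^r}]$-algebra, then multiplication by the Bott classes $b_k\in\TR^\bullet_{2k}(A;\Z/p^r)$ gives, for every $a$, a pro-isomorphism
\[
\bigoplus_{k\ge0}W_\bullet\Omega^{a-2k}_{(A,P)}/p^r\xrightarrow{\ \cong\ }\TR^\bullet_a(A,P;\Z/p^r).
\]
\end{enumerate}
\end{thmalpha}

The hypothesis says that the boundary contains the special fiber. Locally, it covers semistable and log smooth schemes over any discrete valuation ring of mixed characteristic. It also covers regular schemes whose special fiber is a normal crossings divisor with arbitrary multiplicities. There is no assumption on residue fields, and no base ring is needed.

The de Rham--Witt complex enters through the following result, which holds at each finite level and requires no regularity.

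\begin{thmalpha}\label{thm:B}
Let $(A,M)$ be a $p$-torsion-free log quasisyntomic pre-log $\Z_{(p)}$-algebra. For all $n$, $i$ and $r$, there is a natural isomorphism
\[
W_n\Omega^i_{(A,M)}/p^r\xrightarrow{\ \cong\ }H^i(\cW_n(i)/p^r).
\]
\end{thmalpha}

\subsection{Fraction fields of ring spectra}
Ausoni and Rognes \cite{AR09} proposed that the Adams summand has a ``fraction field'', obtained by removing the loci $p=0$ and $v_1=0$, whose $K$-theory resembles that of a local field; see also \cite{Rog14}. Its logarithmic model at height $h$ is the cyclotomic spectrum
\[
\THH(\BP\langle h\rangle,\langle p,v_1,\dots,v_h\rangle),
\]
where $\BP\langle h\rangle$ is any $\mathbb E_2$-form of the truncated Brown--Peterson spectrum. In Construction \ref{constr:res} we resolve it by even cyclotomic spectra. This defines the weight $i$ parts $W_n(i)$ of $\TR^n$ and $\Syn(i)$ of $\TC$ modulo $(p,v_1,\dots,v_h)$, whether or not a Smith--Toda complex exists. Put $q=p^{h+1}$.

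\begin{thmalpha}\label{thm:C}
For $(\BP\langle h\rangle,\langle p,v_1,\dots,v_h\rangle)$, the group $H^j(W_n(i))$ vanishes unless $0\le j\le\min(i,h+1)$, and
\[
v_{h+1}\colon H^j(W_\bullet(i))\to H^j(W_\bullet(i+q-1))
\]
is a pro-isomorphism for all $j\le i$. Its kernel and cokernel are annihilated by the $(h+3)$-fold restriction map.
\end{thmalpha}

\begin{thmalpha}\label{thm:D}
For $(\BP\langle h\rangle,\langle p,v_1,\dots,v_h\rangle)$, the $\F_p[v_{h+1}]$-module $\bigoplus_{i,j}H^j(\Syn(i))$ is free of rank $2^h(p^{h+1}+3)$. It has a basis consisting of
\begin{enumerate}
\item $\binom{h+1}{j}$ classes in each of $H^j(\Syn(j))$ and $H^{j+1}(\Syn(j))$, for $0\le j\le h+1$; and
\item $\binom{h}{j-1}$ further classes in $H^j(\Syn(i))$, for $1\le j\le h+1$ and $j\le i\le j+q-2$.
\end{enumerate}
\end{thmalpha}

For $h=0$ the rank is $p+3$, as for the Galois cohomology of $\mathbb Q_p$. For $h=1$ it is $2p^2+6$, the pattern proposed in \cite{AR09}. After inverting $v_{h+1}$, the dimensions are symmetric under $(j,i)\mapsto(h+2-j,h+1-i)$, as they are for a local field of dimension $h+1$. We do not construct a duality pairing. Nor do we identify this $\TC$ with an iterated cofiber of transfer maps, which would require the main theorem of \cite{Lun25} for several generators.

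\subsection{The role of tame covers}
The original proof of \eqref{eq:hm} determines every differential in the $C_{p^n}$-Tate spectral sequences. Our proof of periodicity avoids this. Adjoin an $\ell$th root $y$ of $\alpha(m)$, with $\ell$ large and prime to $p$, and let the Teichm\"uller class $[y]^2$ act on the cofiber of $v_{h+1}$. At a fixed level $n$, it embeds the original theory as a summand of the theory of the cover. At a slightly higher level it acts as zero, in the range where the Segal conjecture holds. Since it commutes with restriction, the restriction map between these two levels is zero.

\subsection{Related work}
Our main arithmetic input is the $F$-smoothness of regular rings, due to Bhatt--Mathew \cite{BM23}, who use it to study $v_1$ on non-logarithmic syntomic cohomology. Mathew \cite{Mat21} proved that $\TR$ is $K(1)$-local in high degrees for a class of regular rings, and Liu--Wang \cite{LW22} computed $\TC$ of $p$-adic integer rings at all primes by descent. The structure of the de Rham--Witt complex in the smooth case is due to Geisser--Hesselholt \cite{GH06}. The motivic filtration on log $\THH$ is constructed in \cite{BLPO23}, following \cite{BMS19}. Andriopoulos \cite{And24} studies it for log $\TR^n$ and compares it with relative de Rham--Witt forms over $\mathcal O_C$.

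For ring spectra we follow the approach to syntomic cohomology of Hahn--Raksit--Wilson \cite{HRW}. From Hahn--Wilson \cite{HW22} we take the idea of proving the Segal conjecture on an associated graded polynomial algebra. The detection of $v_{h+1}$ by Connes' operator comes from \cite{AR02, HW22}. Splittings obtained by adjoining roots appear in \cite{ABM}, and the log $\THH$ of $\BP\langle h\rangle$ is studied in \cite{Zha26}.

\subsection{Outline}
Section \ref{sec:crit} proves a general periodicity criterion. We verify it for log regular rings in Section \ref{sec:logreg}, and complete the proofs of Theorems \ref{thm:A} and \ref{thm:B} in Section \ref{sec:drw}. Section \ref{sec:bp}, which depends only on Section \ref{sec:crit}, proves Theorems \ref{thm:C} and \ref{thm:D}.

\section{A periodicity criterion}\label{sec:crit}
We first describe the resolutions to which our argument applies. We then prove the criterion, Theorem \ref{thm:crit}.

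\subsection{Conventions}
Spectra and their tensor products are $p$-completed unless we say otherwise, and cyclotomic spectra are $p$-typical. Complexes are indexed cohomologically. A sequence is \emph{regular} on a module if its Koszul complex is a resolution.

For a connective cyclotomic spectrum $X$, we have $X^{tC_{p^{k+1}}}\simeq(X^{tC_p})^{hC_{p^k}}$ and $X^{tS^1}\simeq(X^{tC_p})^{hS^1}$, and
\begin{equation}\label{eq:zigzag}
\TR^n(X)\simeq X^{hC_{p^{n-1}}}\times_{X^{tC_{p^{n-1}}}}\cdots\times_{X^{tC_{p^2}}}X^{hC_p}\times_{X^{tC_p}}X
\end{equation}
is formed along the maps $\mathrm{can}$ and $\varphi$ \cite[Section II.4]{NS18}. The restriction $R$ forgets the first factor, and $F$ is induced by restriction to subgroups.

Fix $h\ge0$ and put $q=p^{h+1}$. An even ring spectrum is complex orientable. Let $v_a$ be the coefficient of $x^{p^a}$ in its $p$-series, let $I=(p,v_1,\dots,v_h)$, and let $I_\infty$ be the ideal generated by all coefficients of the $p$-series. These ideals, and the class $v=v_{h+1}$ modulo $I$, do not depend on the orientation. Modulo $I$ we have
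\begin{equation}\label{eq:pseries}
[p](x)=x^qg(x),\qquad g(x)=v+\sum_{j\ge1}a_jx^j,\qquad a_j\in I_\infty.
\end{equation}

\subsection{Even systems}
Let $E$ be a connective even $\mathbb E_\infty$-algebra in cyclotomic spectra. Let $X$ be a connective even $E$-module such that
\begin{enumerate}
\item[(E1)] $\pi_*X$ is $p$-torsion-free, and $(p,v_1,\dots,v_h)$ is regular on it.
\end{enumerate}
The homotopy fixed point and Tate spectral sequences of $X$, for $S^1$ and for $C_{p^n}$, are then concentrated in even degrees. We set
\begin{gather*}
N=\pi_{2*}X/I,\qquad D^-=\pi_{2*}X^{hS^1}/I,\qquad D=\pi_{2*}X^{tS^1}/I,\\
T_n^-=\pi_{2*}X^{hC_{p^n}}/I,\qquad T_n=\pi_{2*}X^{tC_{p^n}}/I,
\end{gather*}
and write $N(i)$, $D(i)$, and so on for the parts of \emph{weight} $i$, coming from $\pi_{2i}$.

An orientation of $E^{hS^1}$ gives an Euler class $t$ of weight $-1$. By (E1), the graded module $D^-$ is $t$-complete and $t$-torsion-free, with $D^-/t=N$ and $D^-[t^{-1}]=D$. Let $\lambda$ be the character $z\mapsto z^{p^n}$. The cofiber sequence
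\begin{equation}\label{eq:gysin}
(X\otimes S^{-\lambda})^{hS^1}\to X^{hS^1}\to X^{hC_{p^n}}
\end{equation}
and its Tate analog show that $T_n^-=D^-/[p^n](t)$ and $T_n=D/[p^n](t)$. We impose two more conditions:
\begin{enumerate}
\item[(E2)] The ideal $I_\infty$ annihilates $N$ and $T_1$.
\item[(E3)] The map $\mu\colon N(*)\to N(*+q)$ induced by $v/t$ is injective.
\end{enumerate}
Here $v/t$ is a well-defined endomorphism of $D^-$ by (E2).

\begin{lemma}\label{lem:tate}
Assume {\rm (E1)--(E3)}. Then $v$ is injective on $D$, and $[p^n](t)$ acts on $D$ as $v^{\rho_n}$ times an automorphism, where $\rho_n=1+q+\dots+q^{n-1}$. In particular $T_n=D/v^{\rho_n}$, and $(p,\dots,v_h)$ is regular on $\pi_*X^{hC_{p^n}}$ and $\pi_*X^{tC_{p^n}}$.
\end{lemma}

\begin{proof}
By (E2), each $a_j/t$ is an endomorphism of $D^-$, so $g(t)/t$ reduces to $\mu$ modulo $t$. By (E3), it is injective with $t$-torsion-free cokernel. By (E2) again, $v/t$ and $a_j/t$ carry $D^-$ into
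\[
D^-\cap[p](t)D=(g(t)/t)D^-.
\]
Hence $v=g(t)c$ and $a_j=g(t)c_j$ for module endomorphisms $c,c_j$ of $D^-$. From \eqref{eq:pseries} we get $c=1-\sum c_jt^j$, which is invertible. For any multiple $x$ of $t$, it follows that $g(x)=g(t)(c+\sum c_jx^j)$ is $v$ times an automorphism. Take $x=[p^{n-1}](t)$ and use induction on $n$. The last assertion holds because $[p^n](t)$ is injective on $D^-\subset D$.
\end{proof}

\begin{definition}
An \emph{even system} of height $h$ is a cosimplicial pair $(E^\bullet,X^\bullet)$ as above that satisfies (E1)--(E3) termwise. We identify the cosimplicial groups $N(i)$, $T_n(i)$, and so on with their cochain complexes. The system is \emph{sharp} if the fiber of $\varphi\colon N(i)\to T_1(i)$ lies in degrees $\ge i+2$ for every $i\in\Z$.
\end{definition}

In accordance with \eqref{eq:zigzag}, we define graded complexes of $\F_p[v]$-modules
\[
W_n=T^-_{n-1}\times^h_{T_{n-1}}\cdots\times^h_{T_1}T_0^-,\qquad \Syn=\fib(\mathrm{can}-\varphi\colon D^-\to D).
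\]
Let $\Gamma_n\colon W_n\to T_n$ be the projection to $T^-_{n-1}$ followed by $\varphi$. Write $C_n(i)$ for the cofiber of $v\colon W_n(i)\to W_n(i+q-1)$, and $Q_n(i)$ for the cofiber of $v\colon T_n(i)\to T_n(i+q-1)$.

\begin{lemma}\label{lem:range}
Consider an even system.
\begin{enumerate}
\item If it is sharp, the fiber of $\Gamma_n\colon W_n(i)\to T_n(i)$ lies in degrees $\ge i+2$. Consequently, $H^j(C_n(i))\to H^j(Q_n(i))$ is injective for $j\le i$.
\item If each $N(a)$ lies in degrees $\le a$, then the fiber of $R\colon W_{n+1}(i)\to W_n(i)$ lies in degrees $\le i$, and so does $W_n(i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:tate}, the functor $\pi_{2i}(-)/I$ turns \eqref{eq:gysin} into a short exact sequence. The same is true for its Tate analog, and with $X^{tC_p}$ in place of $X$.

For (1), let $\Phi(i)$ be the fiber of $N(i)\to T_1(i)$, and consider the map of short exact sequences induced by $\varphi\colon X\to X^{tC_p}$. The homotopy fixed point filtrations are complete. They filter the fiber on the middle terms with graded pieces $\Phi(i+b)$, and the fiber on the left-hand terms with graded pieces $\Phi(i+1+b)$, for $b\ge0$. So the fiber of $T_n^-(i)\to T_{n+1}(i)$ lies in degrees $\ge i+2$. Since $W_{n+1}\to T_n^-$ has the same fiber as $\Gamma_n$, the first claim follows by induction. The fiber of $C_n(i)\to Q_n(i)$ then lies in degrees $\ge i+1$.

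For (2), the fiber of $R$ is that of $\mathrm{can}\colon T_n^-(i)\to T_n(i)$. Compare \eqref{eq:gysin} with its Tate analog. On the middle terms, $\mathrm{can}$ is injective with cokernel filtered by the $N(a)$ with $0\le a<i$. On the left-hand terms the same holds with $0\le a\le i$. The fiber of $R$ is the fiber of the map between these two cokernels.
\end{proof}

\subsection{Tame covers}
Let $P$ be a toric monoid, written additively. The replete bar construction $B^{\rm rep}(P)$ is the union of the components of the free loop space of $BP^{\rm gp}$ that are indexed by $P$. Thus $Y_P=\Sph[B^{\rm rep}(P)]$ is an $\mathbb E_\infty$-algebra in cyclotomic spectra.

For $m\in P$, the $p^k$-fold iterate of the loop $m$ is fixed by $C_{p^k}$. It defines a class $[m]_k\in\pi_0Y_P^{hC_{p^k}}$, and $\varphi[m]_k=\mathrm{can}[m]_{k+1}$. If $E^\bullet$ is a $Y_P$-algebra, these classes give an operator $[m]$ on $W_n$ and $T_n$ which commutes with $v$, $R$ and $\Gamma_n$. On $T_n$ it is multiplication by $[m]_n$.

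For $\ell$ prime to $p$, put $X_\ell^\bullet=X^\bullet\otimes_{Y_P}Y_{\frac1\ell P}$, and define $E^\bullet_\ell$ in the same way. Let $\nu$ range over the primitive generators of the rays of the dual cone of $P$, so that $P$ is cut out of $P^{\rm gp}$ by the inequalities $\nu\ge0$.

\begin{theorem}\label{thm:crit}
Let $(E^\bullet,X^\bullet)$ be an even system with $E^\bullet$ a $Y_P$-algebra, and let $m\in P$. Suppose that, for every $\ell\ge1$ prime to $p$, the pair $(E_\ell^\bullet,X_\ell^\bullet)$ is a sharp even system and $[m]$ annihilates $T_1(X_\ell)$. Choose $e\ge1$ with $\nu(m)\le e$ for all $\nu$, and $c$ with $p^{c-1}>2e$. Then
\[
R^c\colon H^j(C_{n+c}(i))\to H^j(C_n(i))
\]
is zero for all $n\ge1$ and $j\le i$. In particular, $R^c$ annihilates the kernel and cokernel of $v\colon H^j(W_\bullet(i))\to H^j(W_\bullet(i+q-1))$ for $j\le i$.
\end{theorem}

\begin{proof}
Put $\ell=2ep^n+1$ and $y=m/\ell$, and write $\iota$ for the maps induced by $X^\bullet\to X^\bullet_\ell$.

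We first show that $[2y]\iota$ is injective on $H^*(Q_n(i))$. The $S^1$-equivariant $Y_P$-module $Y_{\frac1\ell P}$ is a direct sum indexed by the cosets of $P^{\rm gp}$ in $\frac1\ell P^{\rm gp}$. The element $x=2p^ny$ satisfies $0\le\nu(x)<1$ for all $\nu$, so
\[
(x+P^{\rm gp})\cap\tfrac1\ell P=x+P.
\]
Moreover, $BP^{\rm gp}\to B(\frac1\ell P^{\rm gp})$ is a $p$-adic equivalence. Multiplication by $[2y]_n$ is therefore a $C_{p^n}$-equivariant equivalence from $Y_P$ to the summand indexed by $x$. Tensoring with $X^\bullet$, we find that $[2y]\iota\colon T_n(X)\to T_n(X_\ell)$ is a split injection of cosimplicial $\F_p[v]$-modules. This proves the claim.

Next we show that $[2y]$ annihilates $H^*(Q_{n+c}(i)(X_\ell))$. By Lemma \ref{lem:tate}, the kernel and the cokernel of $v$ on $T_{n+c}(X_\ell)$ are both isomorphic to $T_1(X_\ell)$ as $\pi_*E_\ell^{tS^1}$-modules, up to a shift of weight. The class $[y]_{n+c}$ lifts termwise to $\pi_0E_\ell^{tS^1}$. It thus acts on both through its restriction to $C_p$, which is $[p^{n+c-1}y]_1$. Since $p^{n+c-1}\ge\ell$, this is a multiple of $[m]_1$ and acts as zero. The complex $Q_{n+c}$ is an extension of the cokernel by a shift of the kernel, so $[2y]=[y]^2$ annihilates its cohomology.

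Now let $z\in H^j(C_{n+c}(i))$ with $j\le i$. By Lemma \ref{lem:range}(1) for $X_\ell$ and the previous paragraph, $[2y]\iota z=0$. Applying $\Gamma_nR^c$ gives $[2y]\iota\,\Gamma_nR^cz=0$, so $\Gamma_nR^cz=0$. By Lemma \ref{lem:range}(1) for $X$, we conclude that $R^cz=0$.
\end{proof}

\begin{corollary}\label{cor:syn}
Under the hypotheses of Theorem \ref{thm:crit}, the map $v\colon H^j(\Syn(i))\to H^j(\Syn(i+q-1))$ is bijective for $j\le i$ and injective for $j=i+1$. If each $N(a)$ lies in degrees $\le a$, it is injective for all $i$ and $j$.
\end{corollary}

\begin{proof}
Cancelling factors, the fiber of $R-F\colon W_{n+1}\to W_n$ is the fiber of $\mathrm{can}-\varphi F\colon T_n^-\to T_n$. By completeness, the limit of the latter is $\Syn$. So $\Syn$ is the fiber of $1-F$ on the derived limit of the $W_n$. The derived limit of the $C_n(i)$ lies in degrees $\ge i+1$ by the theorem, which gives the first claim. Under the additional hypothesis, $\Syn(i)$ lies in degrees $\le i+1$ by Lemma \ref{lem:range}(2).
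\end{proof}

\section{Log regular rings}\label{sec:logreg}
In this section $h=0$. We prove a sharp form of the Segal conjecture for log regular rings and deduce Theorem \ref{thm:A}(1).

\subsection{Recollections from \cite{BLPO23}}\label{subsec:recall}
Write $\LL$ for Gabber's cotangent complex over $\Z$. We call $(A,M)$ \emph{admissible} if $A$ is a $p$-torsion-free $\Z_{(p)}$-algebra, $M$ is integral, and $\LL\otimes^L_AA/p$ has Tor-amplitude in $[-1,0]$. This is the hypothesis of Theorem \ref{thm:B}. We pass to $p$-completions without comment and often omit the monoid from the notation.

We use the following facts about the log quasisyntomic site. Covers are $p$-completely faithfully flat, are stable under base change, and pushouts along them are homotopy pushouts. Every admissible $A$ has a cover whose \v Cech nerve $S^\bullet$ consists of log quasiregular semiperfectoid rings, which we call \emph{basic}. A basic $S$ receives a map from a perfectoid ring $S_0$, and $\LL_S[-1]$ and $\LL_{S/S_0}[-1]$ are $p$-completely flat. Hence $\THH(S)$ is even with $p$-completely flat homotopy groups, as are $\HH(S/\Z)$ and $\HH(S/S_0)$, and $\HH_{2j}(S/\Z)=\bigwedge^j\LL_S[-j]$. The functors $\bigwedge^j\LL$ and $\THH$ are sheaves, and so are the homotopy fixed points and Tate constructions of $\THH$ (cf.\ \cite[Section 3]{BMS19}). Finally, a sheaf on basic rings extends uniquely, or \emph{unfolds}, to admissible rings.

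Let $\cN^i$ and $\cT^i$ be the unfoldings of $\pi_{2i}\THH$ and $\pi_{2i}\THH^{tC_p}$. The next proof shows that these are indeed sheaves. We let $A$ act on $\cT^i(A)$ through $\varphi$, so that $\varphi\colon\cN^i(A)\to\cT^i(A)$ is $A$-linear.

\begin{lemma}\label{lem:pieces}
Let $A$ be admissible.
\begin{enumerate}
\item The complex $\cN^i$ has a finite natural $A$-linear filtration whose graded pieces are shifts of the $\bigwedge^j\LL$. It lies in degrees $\le i$, and the map $\THH\to\HH$ induces an isomorphism $H^i(\cN^i)\cong H^0(\bigwedge^i\LL)$.
\item The complex $\cT^i$ has a complete natural filtration with graded pieces $\cN^a/p$ for $a\ge0$, on which $f\in A$ acts by $f^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=\THH(\Z/\Sph[z])$, where $z\mapsto p$. Then $\pi_*Z=\Z_p[u]$, and there is a cofiber sequence $\THH(\Z)\to Z\to\Sigma^2Z$ of $\THH(\Z)$-modules \cite{KN22}. Tensor it with $\THH(S)$ for basic $S$. Since $Z/u=\Z_p$, we obtain short exact sequences
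\[
0\to\cN^i\to G_i\xrightarrow{\nabla}G_{i-1}\to0,\qquad 0\to G_{i-1}\xrightarrow{u}G_i\to\textstyle\bigwedge^i\LL[-i]\to0.
\]
They unfold to cofiber sequences, which give the filtration and the bound. As $\THH_1(\Z)=0$, the element $\nabla(u)$ is a unit. So $\nabla\circ u$, followed by the projection $G_{i-1}\to\bigwedge^{i-1}\LL[1-i]$, is a unit multiple of that projection. Hence $\nabla$ is surjective on $H^{i-1}$, and $H^i(\cN^i)=H^i(G_i)=H^0(\bigwedge^i\LL)$.

For (2), use the Tate spectral sequence of $\THH(S)$. The composite $S\to\pi_0\THH(S)^{tC_p}\to\pi_0S^{tC_p}=S/p$ is the $p$th power map \cite[Section IV.1]{NS18}.
\end{proof}

\begin{lemma}\label{lem:tor}
Let $(A,P)$ be log regular. If $J\subset P^{\rm gp}\otimes\mathbb Q$ is stable under $P$, then $A\otimes^L_{\Z[P]}\Z[J]$ is discrete and $p$-torsion-free. Moreover, $(A,P)$ is admissible.
\end{lemma}

\begin{proof}
The set $J$ is a disjoint union of filtered unions of translates of ideals $J'\subset P$. It thus suffices to show that $A$ is Tor-independent of each $\Z[P]/\Z[J']$; compare \cite[(6.1)]{Kat94}. We may assume that $A$ is complete local and, after localizing $P$ and splitting off its units, that $P\setminus\{0\}$ maps to the maximal ideal.

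By \cite[(3.2)]{Kat94}, the ring $A$ is then $k[[P\oplus\N^d]]$ for a field $k$, or $C[[P\oplus\N^d]]/(\theta)$ for a Cohen ring $C$ and a series $\theta$ with constant term $p$. In the first case, $A$ is flat over $k[P]$ and $\Z[P]/\Z[J']$ is flat over $\Z$. In the second, $C[[P\oplus\N^d]]$ is flat over $\Z[P]$, and $\theta$ is a non-zero divisor modulo every monomial ideal. This proves Tor-independence.

Over a Noetherian ring, Tor-amplitude can be checked at residue fields. Localize as above, and let $k$ be the residue field. Then $\bar A=A\otimes^L_{\Z[P]}\Z$ is a regular local ring, so $\LL_{A/\Z[P]}\otimes^L k=\LL_{\bar A}\otimes^L k$ lies in degrees $[-1,0]$. Since $\LL_{(\Z[P],P)}$ is free, $(A,P)$ is admissible.
\end{proof}

\subsection{The Segal conjecture}
Bhatt and Mathew \cite[Definition 4.1, Theorem 4.15]{BM23} prove that regular rings are $F$-smooth. For a $p$-torsion-free regular ring with trivial log structure, this includes the Nygaard completeness of prismatic cohomology and the statement
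\begin{equation}\label{eq:segal}
\fib(\varphi\colon\cN^i\to\cT^i)/p\ \text{ lies in degrees }\ge i+2\text{ for all }i\in\Z.
\end{equation}

\begin{proposition}\label{prop:segal}
Every log regular ring satisfies \eqref{eq:segal}.
\end{proposition}

\begin{proof}
Suppose first that $P=\N^s$, with generators mapping to $x_1,\dots,x_s$. Then $A$ is regular, and at each prime the non-units among the $x_k$ are part of a regular system of parameters. Choose a prime $\ell>p$ and put
\[
O=\Z_{(p)}[\zeta_\ell],\qquad A'=O\otimes A[y_1,\dots,y_s]/(y_k^\ell-x_k),\qquad y=y_1\cdots y_s.
\]
The ring $A'$ is regular. Let $P'$ be the free monoid on the $y_k$. The group $\mu_\ell^s$, of order prime to $p$, acts on $A'$ and on the log structure associated with $P'$. Let $\chi$ be the character by which it acts on $y$, and denote isotypic summands by subscripts. Our functors only depend on the associated log structure, by Lemma \ref{lem:pieces} and the same property of $\LL$. For $0<b<\ell$, we claim that both maps in
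\begin{equation}\label{eq:isotypic}
O\otimes\mathcal F(A,P)\xrightarrow{\ y^b\ }\mathcal F(A',P')_{\chi^b}\longleftarrow\mathcal F(A')_{\chi^b}
\end{equation}
are equivalences for $\mathcal F=\bigwedge^j\LL$.

The first is an equivalence since $\LL_{(A',P')}=A'\otimes_A\LL_{(A,P)}$. For the second, use the transitivity filtration for $\Z\to\Z[y_1,\dots,y_s]\to A'$. On graded pieces we obtain the inclusions $\Omega^a_{\Z[y_k]}\to\Omega^a_{(\Z[y_k],P')}$, tensored over $\Z[x_k]$ with $O\otimes\bigwedge^{j-a}\LL_{A/\Z[x_k]}$. These inclusions are bijective on $\chi^b$-parts, because a monomial of character $\chi^b$ is divisible by every $y_k$.

By Lemma \ref{lem:pieces}(1), the claim also holds for $\mathcal F=\cN^i$. By Lemma \ref{lem:pieces}(2), the case $b=p$ for the $\cN^a$ gives the case $b=1$ for $\cT^i$, since Frobenius is bijective on $O/p$. So $O\otimes\fib(\varphi)(A,P)$ is a summand of $\fib(\varphi)(A')$, and \eqref{eq:segal} follows from the theorem of Bhatt--Mathew. The case $P=\N^s\oplus\Z^{s'}$ follows as well, as it has the same log structure.

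In general, subdivide the dual cone of $P$ into a regular fan. For a cone $\sigma$ of this fan, put $P_\sigma=\sigma^\vee\cap P^{\rm gp}$ and $A_\sigma=A\otimes_{\Z[P]}\Z[P_\sigma]$. Then $(A_\sigma,P_\sigma)$ is log \'etale over $(A,P)$, hence log regular \cite[(8.2)]{Kat94}, and it is of the type just treated. The derived limit of the $\Z[P_\sigma]$ over the finite poset of cones is $\Z[P]$ \cite[Section 3.5]{Ful93}. By Lemma \ref{lem:tor}, we get $A\simeq\lim_\sigma A_\sigma$ and $\LL_{(A_\sigma,P_\sigma)}=A_\sigma\otimes^L_A\LL_{(A,P)}$. Hence each of $\bigwedge^j\LL$, $\cN^i$ and $\cT^i$ takes $(A,P)$ to the limit of its values on the $(A_\sigma,P_\sigma)$. Limits preserve the bound in \eqref{eq:segal}.
\end{proof}

\begin{proposition}\label{prop:logregsystem}
Let $(A,P)$ be log regular, let $S^\bullet$ be as in Section \ref{subsec:recall}, and put $E^\bullet=X^\bullet=\THH(S^\bullet)$. Then $X^\bullet_\ell$ is a sharp even system of height $0$ for every $\ell$ prime to $p$.
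\end{proposition}

\begin{proof}
The pre-log ring $A_\ell=(A\otimes_{\Z[P]}\Z[\frac1\ell P],\frac1\ell P)$ is log regular by \cite[(8.2)]{Kat94} and Lemma \ref{lem:tor}, and $\LL_{A_\ell/A}=0$. We have $X_\ell^\bullet=\THH(S_\ell^\bullet)$, where $S_\ell^\bullet=S^\bullet\otimes_AA_\ell$ is the \v Cech nerve of a cover of $A_\ell$.

Fix a term $S_\ell$ and a perfectoid $S_0\to S$. Then $\LL_{S_\ell/S_0}[-1]$ is $p$-completely flat. Let $u\in\THH_2(S_0)$ be the generator. It follows that $\THH(S_\ell)/u=\HH(S_\ell/S_0)$ is even and $p$-torsion-free. So $\THH(S_\ell)$ is even and $p$-torsion-free, and $u$ is injective on $N$. This gives (E1). Condition (E2) holds because $\THH(S_\ell)$ and $\THH(S_\ell)^{tC_p}$ are $\Z$-algebras.

By \cite[Proposition 6.2]{BMS19}, up to units we have $[p](t)=\varphi(\xi)t$ and $\xi=ut$ in $\TC^-_*(S_0)$, with $\xi$ a generator of the kernel of $A_{\rm inf}(S_0)\to S_0$. Since $\varphi(\xi)\equiv\xi^p$ modulo $p$, the operator $\mu$ is a unit multiple of $u^p$. This gives (E3).

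By Lemma \ref{lem:pieces}(1), the complex $\cN^i(S_\ell)=\cN^i(S)\otimes_SS_\ell$ is discrete, so it equals $\pi_{2i}\THH(S_\ell)$. By Lemma \ref{lem:pieces}(2), also $\cT^i(S_\ell)=\pi_{2i}\THH(S_\ell)^{tC_p}$. By descent, $N(i)\to T_1(i)$ is the map $\cN^i(A_\ell)/p\to\cT^i(A_\ell)/p$. Sharpness is now Proposition \ref{prop:segal}.
\end{proof}

\subsection{The motivic filtration on $\TR^n$}\label{subsec:motfil}
For basic $S$, all terms of \eqref{eq:zigzag} are even. Applying $\tau_{\ge2i}$ to each of them and forming the limit therefore gives $\tau_{\ge2i-1}\TR^n(S)$. We define $\Fil^i\TR^n$ to be the unfolding of this sheaf. It is a complete multiplicative filtration of $\Fil^0\TR^n=\TR^n$, and we set $\cW_n(i)=\gr^i\TR^n[-2i]$. By the last assertion of Lemma \ref{lem:tate}, the complex $\cW_n(i)/p$ of a log regular ring is the complex $W_n(i)$ of the system in Proposition \ref{prop:logregsystem}.

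\begin{proof}[Proof of Theorem \ref{thm:A}(1)]
The operator $[m]$ acts on $T_1(X_\ell)$ by $\varphi(\alpha(m))$, which is a multiple of $p$. So Theorem \ref{thm:crit} applies to the system of Proposition \ref{prop:logregsystem}.
\end{proof}

\section{The de Rham--Witt complex}\label{sec:drw}
We now identify the groups $\cE_n^i=H^i(\cW_n(i))$ for admissible $(A,M)$. Together with periodicity, this will determine $\TR^\bullet$.

\begin{definition}
A \emph{log Witt complex} over $(A,M)$ is a tower of graded commutative rings $(\cE^*_n,R)$ with the following data, all compatible with $R$: additive operators $F$, $V$ and $d$; ring maps $W_n(A)\to\cE_n^0$ commuting with $F$ and $V$; and monoid maps $\dlog\colon M\to\cE_n^1$. With $\eta=[-1]d[-1]$, we require:
\begin{enumerate}
\item[(a)] $d$ is a derivation and $dd=\eta d$;
\item[(b)] $F$ is a ring map, $FV=p$, $V(F(x)y)=xV(y)$, and $FdV=d+(p-1)\eta$;
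\item[(c)] $Fd[a]=[a]^{p-1}d[a]$, $d[\alpha(m)]=[\alpha(m)]\dlog m$, $F\dlog m=\dlog m$, $d\dlog m=0$, and $(\dlog m)^2=\eta\dlog m$.
\end{enumerate}
The initial such object is the de Rham--Witt complex $W_\bullet\Omega^*_{(A,M)}$.
\end{definition}

For odd $p$ we have $\eta=0$, and this is the definition of \cite{HM03, HM04}. The terms involving $\eta$ in (a) and (b) are those of Costeanu \cite{Cos08}.

The groups $\TR^\bullet_*(A,M)$ form a log Witt complex, with $d$ Connes' operator and $\eta$ the Hopf class. Indeed, (a), (b) and the first relation in (c) are proved in \cite{Hes96, HM04, Cos08}, and (a) and (b) come from natural homotopies. The class $\dlog m$ comes from the circle of constant loops in $B^{\rm rep}(\N)$, and the remaining relations hold already for $Y_\N$. For the last one, note that the fundamental class $\delta\in\pi_1\Sph[S^1]$ satisfies $\delta^2=\eta\delta$.

\begin{lemma}\label{lem:witt}
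The complex $\cW_n(i)$ lies in degrees $[0,i]$ and has a finite natural filtration by shifts of the $\bigwedge^j\LL$. The groups $\cE^i_n=\pi_i\Fil^i\TR^n$ form a log Witt complex that maps to $\TR^\bullet_*$, and $W_n\Omega^i_{(A,M)}/p^r\to\cE_n^i/p^r$ is surjective.
\end{lemma}

\begin{proof}
On a basic ring, the fiber of $R\colon\TR^{n+1}\to\TR^n$ is $Z=\THH_{hC_{p^n}}$, and the induced filtration is $\tau_{\ge2i-1}Z$. The homotopy orbit spectral sequence degenerates, since $\THH_*$ is even and $p$-torsion-free. So $\pi_{2i}Z=\THH_{2i}$, while $\pi_{2i-1}Z$ is filtered by the groups $\THH_{2a}/p^n$ with $0\le a<i$. The fiber $K(i)$ of $R\colon\cW_{n+1}(i)\to\cW_n(i)$ is thus filtered by $\cN^i$ and the $\cN^a/p^n[-1]$ with $a<i$. Now Lemma \ref{lem:pieces}(1) gives the first assertion. It follows that $\Fil^i$ is $i$-connective with bottom group $\cE^i_n$. It also follows that $\cE_n^i\to\TR_i^n$ is bijective for $i\le1$ and injective for $i=2$.

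The maps $R$, $F$ and $V$ preserve $\tau_{\ge2i-1}\TR^n$. Products and $d$ are defined on each term $Z'$ of \eqref{eq:zigzag}, where $d$ lifts uniquely to $\Sigma\tau_{\ge2i}Z'\to\tau_{\ge2i+1}Z'=\tau_{\ge2i+2}Z'$. A natural map with $(2j-2)$-connective source has at most one lift, up to homotopy, to $\tau_{\ge2j-1}$ of its target. Applied to the diagram of the terms $Z'$, this lifts the homotopies for (a) to the filtered level. Applied to $\TR^n$, it lifts those for (b) and the compatibilities with $R$. The relations (c) lie in degrees $\le2$, so they can be checked in $\TR_*^n$.

On a basic ring, $V^n$ is the map $\THH\to Z$, which identifies $\THH_{2i}$ with $\pi_{2i}Z$. The map $dV^n$ sends $\THH_{2i-2}$ onto the subgroup $H_1(C_{p^n};\THH_{2i-2})$ of $\pi_{2i-1}Z$, because the orbit $S^1/C_{p^n}\to BC_{p^n}$ is surjective on $\pi_1$. Hence the cofiber of
\[
(V^n,dV^n)\colon\cN^i\oplus\cN^{i-1}[-1]\to K(i)
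\]
is filtered by $\cN^{i-1}$ and the $\cN^a/p^n[-1]$ with $a\le i-2$. It therefore lies in degrees $<i$. So the kernel of $R\colon\cE^i_{n+1}\to\cE^i_n$ is $V^n\cE_1^i+dV^n\cE_1^{i-1}$. By Lemma \ref{lem:pieces}(1), we have $\cE_1^*/p^r=\Omega^*_{(A,M)}/p^r$. Surjectivity follows by induction on $n$.
\end{proof}

\begin{lemma}\label{lem:free}
Let $B=\Z_{(p)}[x_1,\dots,x_s]$, with the pre-log structure freely generated by a subset $\Sigma$ of the variables. Then the map from $W_n\Omega^i_{(B,\Sigma)}$ to the uncompleted group $\TR^n_i(B,\Sigma)$ is split injective.
\end{lemma}

\begin{proof}
Suppose that $s=0$. By \cite{HM04, Cos08}, the group $W_n\Omega^i_{\Z_{(p)}}$ vanishes for $i\ge2$. For $i=1$ it is generated by the classes $dV^k(1)$ with $0<k<n$, which are killed by $p^k$. It surjects onto $\TR^n_1(\Z_{(p)})$ by Lemma \ref{lem:witt}, and this group has order $p^{n(n-1)/2}$ by \cite[Theorem B]{AGH09}. So the map is bijective for $i=1$, as it is for $i=0$.

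For any $\Z_{(p)}$-algebra $B'$, every element of $W_n\Omega^*_{B'[x]}$ is uniquely a finite sum of terms
\begin{equation}\label{eq:poly}
\begin{gathered}
\omega[x]^j\quad(j\ge0),\qquad \omega[x]^{j-1}d[x]\quad(j\ge1),\\
V^k(\omega[x]^j),\quad dV^k(\omega[x]^j)\quad(0<k<n,\ j\ge1,\ p\nmid j),
\end{gathered}
\end{equation}
with coefficients $\omega$ from $B'$. The same holds for $\TR^n_*(B'[x])$. See \cite[Theorems B and C]{HM04}, and \cite{Cos08, Hes09} for $p=2$. This proves the lemma when $\Sigma$ is empty.

For $J\subset\Sigma$, let $B_J$ be the polynomial ring on the variables outside $J$, and put $\dlog x_J=\prod_{x\in J}\dlog x$. The cyclotomic splitting $Y_\N\simeq\THH(\Sph[x])\oplus\Sph[1]$ of \cite[Section 2]{Lun25} gives
\[
\TR^n_*(B,\Sigma)=\bigoplus_{J\subset\Sigma}\TR^n_{*-|J|}(B_J)\dlog x_J.
\]
It remains to show that the groups $W_n\Omega^*_{B_J}\dlog x_J$ span $W_n\Omega^*_{(B,\Sigma)}$. The groups $W_n\Omega^*_B\dlog x_J$ span a sub-log Witt complex, hence everything. If $j\ge1$, then the product of any term of \eqref{eq:poly} with $\dlog x$ comes from $W_n\Omega^*_B$, by (a), (b) and (c). Induction on $|J|$ finishes the proof.
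\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We have $H^i(\cW_n(i)/p^r)=\cE^i_n/p^r$. For free pre-log rings, the comparison map is injective by Lemma \ref{lem:free} and a filtered colimit argument. It is surjective by Lemma \ref{lem:witt}.

In general, choose a simplicial resolution $B_\bullet\to(A,M)$ by free pre-log $\Z_{(p)}$-algebras. The functors $\bigwedge^j\LL/p^r$ commute with its realization, and so does $\cW_n(i)/p^r$ by Lemma \ref{lem:witt}. The top cohomology group of the latter is therefore the coequalizer of its values on $B_1\rightrightarrows B_0$. The same is true of $W_n\Omega^i/p^r$, since Witt vectors and the relations (a)--(c) are compatible with reflexive coequalizers.
\end{proof}

\subsection{The Bott classes}
Let $O=\Z_{(p)}[\zeta_{p^r}]$ with trivial log structure. The chosen root of unity gives a syntomic class $\beta\in H^0(\Z/p^r(1)(O))=\mu_{p^r}(O)$ \cite[Section 7.4]{BMS19}. Hence it gives compatible classes $\beta\in H^0(\cW_n(1)/p^r)$. Modulo $p$, the class $\beta^{p-1}$ is a unit multiple of $v_1$. Indeed, both are non-zero in $H^0(\Z/p(p-1)(\mathcal O_{\mathbb C_p}))=\F_p$, into which the corresponding group for $O$ injects; cf.\ \cite[Construction 2.7]{BM23}.

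Run the proof of Lemma \ref{lem:pieces}(1) for $O$, with $z$ mapping to a uniformizer. It shows that $\cN^i(O)$ is a two-term complex in degrees $0$ and $1$ \cite{KN22}. The graded ring $\cT^*(O)/p$ is a localization of $\cN^*(O)/p$ \cite[Proposition 2.6]{BM23}, so it also lies in degrees $[0,1]$. By Lemmas \ref{lem:tate}, \ref{lem:range} and \ref{lem:witt}, the same is true of $\cW_n(i)(O)/p^r$. Thus
\[
\TR^n_{2k}(O;\Z/p^r)=H^0(\cW_n(k)(O)/p^r).
\]
We define $b_k$ to be the class corresponding to $\beta^k$. It lifts to $\Fil^k$, is killed by $p^r$, and is compatible with $R$. The map in Theorem \ref{thm:A}(2) multiplies $b_k$ by integral classes, so it needs no product on the Moore spectrum.

\begin{proof}[Proof of Theorem \ref{thm:A}(2)]
Fix $j$, and consider the sequence of pro-groups $H^j(\cW_\bullet(i)/p)$ for $i\ge j$, with maps given by $\beta$. By part (1), every composite of $p-1$ consecutive maps is a pro-isomorphism. Hence each map is one. As $H^{i+1}(\cW_n(i)/p)=0$, the cofiber of $\beta\colon\cW_\bullet(i)/p\to\cW_\bullet(i+1)/p$ is pro-zero in degrees $\le i$. The same then holds modulo $p^r$, by the $p$-adic filtration. With Theorem \ref{thm:B}, we obtain pro-isomorphisms
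\[
\beta^{i-j}\colon W_\bullet\Omega^j_{(A,P)}/p^r\xrightarrow{\ \cong\ }H^j(\cW_\bullet(i)/p^r),\qquad j\le i.
\]
The class $\beta^{i-j}\omega$ lifts to $\omega b_{i-j}\in\pi_{2i-j}(\Fil^i\TR^n/p^r)$. So the long exact sequences of the motivic filtration break into short exact sequences of pro-groups. By descending induction on $i$, the map
\[
\bigoplus_{0\le k\le a-i}W_\bullet\Omega^{a-2k}_{(A,P)}/p^r\to\pi_a(\Fil^i\TR^\bullet/p^r)
\]
is a pro-isomorphism; both sides vanish for $i>a$. The case $i=0$ is the theorem.
\end{proof}

\section{Truncated Brown--Peterson spectra}\label{sec:bp}
We return to arbitrary $h$. After constructing an even resolution, we check the hypotheses of Theorem \ref{thm:crit}. We then compute syntomic cohomology.

\subsection{The setup of \cite{RSS26}}
Let $A$ be an $\mathbb E_2$-ring with $\pi_*A=\Z_p[v_1,\dots,v_h]$, where the $v_a$ are the classes defined by a complex orientation. Put $w_a=p^a-1$. Let $\Sph[x_a]$ be the graded $\mathbb E_2$-ring which is free as an $\mathbb E_1$-ring on a class of degree $2w_a$. We fix an $\mathbb E_2$-map
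\[
\Sph[x_0]\otimes\dots\otimes\Sph[x_h]\to A,\qquad x_0\mapsto p,\quad x_a\mapsto v_a\ \ (a\ge1).
\]
Such maps exist because $A$ is even and the source has only even $\mathbb E_2$-cells; cf.\ \cite[Section 4]{RSS26}.

Let $Y^{(a)}=\bigoplus_{m\ge0}Y^{(a)}_m$ be the non-negatively graded part of $\THH(\Sph[x_a^{\pm1}])$. It is an $\mathbb E_1$-algebra in graded cyclotomic spectra, and $Y^{(0)}=Y_\N$. We use the following facts from \cite{RSS26}, which are recalled in \cite[Section 2]{Lun25}. The unit of $Y_0^{(a)}$ and a class $\delta_a=\dlog x_a$ give a cyclotomic equivalence $Y^{(a)}_0\simeq\Sph\oplus\Sph[1]$. For $m\ge1$,
\begin{equation}\label{eq:weightm}
Y^{(a)}_m=\THH(\Sph[x_a])_m\simeq S^1_+\wedge_{C_m}(S^{2w_a})^{\wedge m}.
\end{equation}
Put $Y=\bigotimes_aY^{(a)}$, with summands $Y_m$ for $m\in\N^{h+1}$. Each $Y_m$ is a free $Y_0$-module on $x^m$. The object of interest is
\[
X=\THH(A,\langle p,v_1,\dots,v_h\rangle)=\THH(A)\otimes_{\THH(\Sph[x_0,\dots,x_h])}Y.
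\]
It is a $(\THH(A),Y)$-bimodule in cyclotomic spectra. We shall not use any product on $X$.

\begin{lemma}\label{lem:augment}
Give $\MU$ the trivial cyclotomic structure. There is a map $Y_0^{(a)}\to\MU$ of $\mathbb E_1$-algebras in cyclotomic spectra.
\end{lemma}

\begin{proof}
The $\TC$ of this cyclotomic spectrum is $\MU\otimes\TC(\Sph)\simeq\MU\oplus(\MU\otimes\Sigma\mathbb{CP}^\infty_{-1})$ \cite{BHM93, CMM21}. So a map $\Sigma^{2k}\MU\to\MU$ of cyclotomic $\MU$-modules is null as soon as it is zero on homotopy groups.

Put $L=Y^{(a)}_0\otimes\MU$. We construct cyclotomic $L$-modules $L=K_1\to K_2\to\cdots$, such that $K_k\simeq\MU\oplus\Sigma^{2k-1}\MU$ as cyclotomic $\MU$-modules under $\MU$. Given $K_k$, let $K_{k+1}$ be the cofiber of the map $\Sigma^{2k-1}L\to K_k$ determined by the second summand. As an $\MU$-module, it is the cofiber of a map $f\colon\Sigma^{2k}\MU\to\MU$.

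On underlying spectra, the truncation $Y_0^{(a)}\to\Z_p$ gives an $L$-linear map $L\to\Z\otimes\MU$. It extends over $K_{k+1}$, since the target is even and the cells are attached along odd spheres. As $\pi_*\MU\to H_*\MU$ is injective, so is $\pi_*\MU\to\pi_*K_{k+1}$. Hence $f$ is null, which completes the induction.

The colimit of the $K_k$ is an $L$-module whose underlying cyclotomic $\MU$-module is $\MU$. The action defines the required algebra map $L\to\mathrm{End}_{\MU}(\MU)=\MU$.
\end{proof}

\begin{construction}\label{constr:res}
For $a\ge1$, choose a map as in Lemma \ref{lem:augment}. For $a=0$, use the $\mathbb E_\infty$-map $\Sph[S^1]\to\Sph\to\MU$. Let $B_a^\bullet$ be the Amitsur complex of $Y_0^{(a)}\to\MU$, so that $B_a^k$ is the $(k+1)$-fold tensor power of $\MU$ over $Y_0^{(a)}$. Put
\[
B^\bullet=\bigotimes_aB_a^\bullet,\qquad X^\bullet=X\otimes_{Y_0}B^\bullet,\qquad E^\bullet=Y_\N\otimes_{Y_0^{(0)}}B_0^\bullet.
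\]
Then $E^k\simeq\MU^{\otimes(k+1)}[\N\times(\mathbb{CP}^\infty)^k]$ is an even $\mathbb E_\infty$-ring, as is $E^k_\ell$, and $X^\bullet$ is an $E^\bullet$-module. The complexes $W_n(i)$ and $\Syn(i)$ in Theorems \ref{thm:C} and \ref{thm:D} are those of this pair, for any of the choices made.
\end{construction}

The fiber of $Y_0^{(a)}\to\MU$ is $1$-connective, so the partial totalizations of $X^\bullet$ approximate $X$ with increasing connectivity. Thus $X^\bullet$ resolves $X$, also after forming homotopy fixed points or Tate constructions.

Let $\Lambda^*$ be the exterior algebra over $\F_p$ on $\delta_0,\dots,\delta_h$, each of cohomological degree $1$ and weight $1$. Write $\THH_*(\F_p)=\F_p[u]$, with $u$ of weight $1$.

\begin{lemma}\label{lem:model}
The homology $H_*(B^k;\F_p)$ is even, and the cohomology of the cosimplicial group $H_{2*}(B^\bullet;\F_p)$ is $\Lambda^*$. For $m\in\{0,\dots,p-1\}^{h+1}$, the spectra $(\THH(\F_p)\otimes Y_m\otimes_{Y_0}B^k)^{tC_p}$ are even. Write $U_m$ for their cosimplicial homotopy. Then $U_m$ is acyclic for $m\ne0$, and the Frobenius $\pi_{2*}(\THH(\F_p)\otimes B^\bullet)\to U_0$ induces the localization
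\[
\F_p[u]\otimes\Lambda^*\to\F_p[u^{\pm1}]\otimes\Lambda^*
\]
on cohomology.
\end{lemma}

\begin{proof}
The $\mathbb E_1$-$\F_p$-algebra $\F_p[S^1]$ has one cell in each odd dimension. By obstruction theory, it is equivalent to $\F_p\otimes Y_0^{(a)}$, and it has a unique map to $\F_p\otimes\MU$ up to homotopy. So $H_*(B_a^\bullet)$ is the tensor product of the Amitsur complex of $\F_p\to H_*\MU$ and the cobar complex of $H_*(\mathbb{CP}^\infty)$. This proves the first assertion.

We have $\TC^-_*(\F_p)=\Z_p[u,t]/(ut-p)$ and $\THH(\F_p)/u=\F_p$ \cite[Section IV.4]{NS18}. For a spectrum $Z$ with $S^1$-action, it follows that
\[
(\THH(\F_p)\otimes Z)^{tC_p}\simeq(\THH(\F_p)\otimes Z)^{tS^1}/p\simeq(\F_p\otimes Z)^{tS^1},
\]
naturally in $Z$. This gives evenness. It also gives a complete filtration of $U_m(i)$ with graded pieces $H_{2b}(Y_m\otimes_{Y_0}B^\bullet)$. Their cohomology is $H_*(Y_m)=x^m\Lambda^*$, with $\Lambda^j$ in filtration $b=j+\sum m_aw_a$. So only the first differential can be non-zero, and it is Connes' operator on $H_*(Y_m)$, as in \cite[Section 5.2]{BMS19}. By \eqref{eq:weightm}, this operator is acyclic on $H_*(Y^{(a)}_{m_a})$ if $0<m_a<p$. Hence $U_m$ is acyclic for $m\ne0$. For $m=0$ the action is trivial, and $H^*(U_0)=\F_p[t^{\pm1}]\otimes\Lambda^*$.

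The descent spectral sequences for $\THH(\F_p)\otimes Y_0$ and its Tate construction now degenerate by a dimension count. As $Y_0$ is a sum of trivial cyclotomic spheres, the Frobenius on their abutments inverts $u$. After inverting $u$, it is in each degree a filtration-preserving bijection of finite-dimensional spaces whose graded pieces have equal dimensions. It is therefore bijective on graded pieces.
\end{proof}

\begin{proposition}\label{prop:bpsegal}
For $\ell$ prime to $p$, the spectra $X^k_\ell$ are even and satisfy {\rm (E1)} and {\rm (E2)}. The fiber of $N(i)\to T_1(i)$ lies in degrees $\ge i+2$, and $[p^h]$ annihilates $T_1(X_\ell)$, where $p^h\in\N$. For $\ell=1$, the projection $X^\bullet\to\THH(\F_p)\otimes B^\bullet$ induces an isomorphism $N\cong\pi_{2*}(\THH(\F_p)\otimes B^\bullet)$ and a quasi-isomorphism $T_1\to U_0$.
\end{proposition}

\begin{proof}
Both $X^k_\ell$ and its Tate construction are modules over $A\otimes\MU$, the latter via $\varphi$. In $\pi_*(A\otimes\MU)$, the ideals $I$ and $I_\infty$ may be computed from either factor, and they coincide since $\pi_*A/I=\F_p$. This gives (E2), and it lets us form quotients by $I$ using the elements $p,v_1,\dots,v_h$ of $\pi_*A$.

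Give $A$ its Whitehead filtration, and place $x_a$ in filtration $2w_a$. By connectivity, our $\mathbb E_2$-map lifts uniquely to a filtered one. The associated graded of $A$ is a graded $\mathbb E_2$-$\Z$-algebra whose $w$th piece is concentrated in homotopical degree $w$. Such algebras, and maps between them, are determined by their homotopy rings. So $\gr A\simeq\Z_p\otimes\Sph[x_1,\dots,x_h]$, with $x_0\mapsto p$. We obtain a filtration of $X_\ell^\bullet$ by increasingly connective terms, for which $\varphi$ multiplies the filtration by $p$ \cite[Appendix A]{AMMN22}. Its associated graded is
\[
\gr X_\ell^\bullet=\bigoplus_{m\in\N^h}Z_m,\qquad Z_m=\Bigl(\THH(V,\langle\pi\rangle)\otimes\bigotimes_{a\ge1}Y^{(a)}_{m_a}\Bigr)\otimes_{Y_0}B^\bullet,
\]
where $V=\Z_p[\pi]$ with $\pi^\ell=p$. Here $v_a$ acts by left multiplication by $x_a$.

We have $Z_m/\pi\simeq\THH(\F_p)\otimes Y_{(0,m)}\otimes_{Y_0}B^\bullet$, which is even by Lemma \ref{lem:model}. So $Z_m$ is even and $\pi$-torsion-free. This gives evenness of $X_\ell^k$, condition (E1), and the identification $N=\pi_{2*}Z_0/p$.

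We turn to Tate constructions. The class $\varphi(x_a)$ is invertible once $x_a$ is inverted. It therefore maps $Z_m^{tC_p}$ by an equivalence to $Z_{m'}^{tC_p}$, where $m'$ is obtained by adding $p$ to $m_a$. So the $\varphi(v_a)$ form a regular sequence on the associated graded. By completeness, $T_1$ has a finite filtration whose associated graded is
\[
\bigoplus_{m\in\{0,\dots,p-1\}^h}\pi_{2*}Z_m^{tC_p}/p.
\]
The operator $[1]$ acts on it by $\varphi(\pi)^\ell=p=0$. There are at most $p^h$ non-zero graded pieces, so $[p^h]=0$ on $T_1$.

In the same way, $\varphi(\pi)$ identifies $Z_m^{tC_p}$ with the Tate construction of the submodule of $Z_m$ obtained by using only the summands $Y^{(0)}_{m_0}$ with $m_0\ge p$. The cofiber is filtered by even spectra with homotopy $U_{(m_0,m)}$ for $0\le m_0<p$. By Lemma \ref{lem:model}, all of these are acyclic except for $U_0$. Filtering by powers of $\pi$, we conclude that $N\to T_1$ is quasi-isomorphic to an $\ell$-fold extension of copies of the Frobenius map in Lemma \ref{lem:model}. In weight $i$, that map is injective on cohomology, with cokernel $\bigoplus_{j>i}u^{i-j}\Lambda^j$. Its fiber thus lies in degrees $\ge i+2$.
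\end{proof}

\begin{lemma}\label{lem:detect}
The spectra $X_\ell^k$ satisfy {\rm (E3)}.
\end{lemma}

\begin{proof}
Form $Z=X_\ell^k\otimes_{\MU}\MU/I$, a spectrum with $S^1$-action and homotopy $N$. Since $v$ is zero on $N$, the homotopy of $Z/v$ consists of a copy of $N$ in even degrees and a copy of $N$ in odd degrees. The first differential in its homotopy fixed point spectral sequence is $td$, with $d$ Connes' operator. By the geometric boundary theorem, $d$ carries the odd copy to the even copy by $\pm\mu$.

As $v=0$ in $\pi_*(A\otimes\MU/I)$, there is a class $\tau\in\pi_{2q-1}(A\otimes\MU/(I,v))$ with boundary $1$. Let $z\in\pi_*X_\ell^k$ have image $\bar z\in N$. Then $\tau z\in\pi_*(Z/v)$ has boundary $\bar z$, and $dz=0$ by evenness. Hence $\mu(\bar z)=\pm d(\tau)z$. This formula only involves the underlying $\THH(A)\otimes\MU$-module of $X^k_\ell$, which is a sum of $\ell$ copies of $X^k$. So we may assume that $\ell=1$.

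Write the image of $d(\tau)$ in
\[
\pi_*(\THH(\F_p)\otimes\MU/(I,v))=\F_p[u]\otimes H_*(\MU/(I,v))
\]
as $cu^q$ plus terms of lower degree in $u$. We claim that $c\ne0$. The image of $\tau$ in the dual Steenrod algebra is a unit multiple of $\tau_{h+1}$ modulo decomposables, since the Bockstein of $v_{h+1}$ is the Milnor operation $Q_{h+1}$. (For $p=2$, read $\xi_{h+2}$ for $\tau_{h+1}$.) The composite
\[
H_*(\F_p)\xrightarrow{\ d\ }H_{*+1}\THH(\F_p)\to\THH_{*+1}(\F_p)
\]
kills decomposables. By B\"okstedt's computation \cite[Section 5]{HM97}, it sends $\tau_{h+1}$ to a unit multiple of $u^q$. This proves the claim.

By Proposition \ref{prop:bpsegal}, a non-zero $\bar z$ is a non-zero polynomial in $u$ with coefficients in $H_*(B^k)$. The map $H_*(B^k)\to H_*(B^k/(I,v))$ is injective, because $I_\infty$ is zero in mod $p$ homology. Comparing leading coefficients, we find that $d(\tau)z\neq0$.
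\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Proposition \ref{prop:bpsegal} and Lemma \ref{lem:detect}, Theorem \ref{thm:crit} applies with $P=\N$, $m=e=p^h$ and $c=h+3$. We have $H^*(N)=\F_p[u]\otimes\Lambda^*$, so $N(a)$ lies in degrees $\le a$. By Lemma \ref{lem:range}, the group $H^j(W_n(i))$ vanishes for $j>i$ and equals $H^j(T_n(i))$ for $j\le i$. By Lemma \ref{lem:tate}, the complex $T_n$ is an iterated extension of copies of $T_1$, which lies in degrees $\le h+1$.
\end{proof}

\subsection{The Nygaard filtration on $T_1$}\label{subsec:nygaard}
From now on $\ell=1$. The filtration $\Fil^aD(i)=t^{a-i}D^-(a)$ has graded pieces $N(a)$. It induces a complete filtration of $T_1(i)=(D/v)(i)$ with graded pieces $N(a)/\mu N(a-q)$.

Right multiplication by $\delta_a$ is a cyclotomic $E^\bullet$-linear map $\Sigma X^\bullet\to X^\bullet$. Its cofiber is again an even system. The connecting maps therefore define operators $\delta_a$, of degree $1$ and weight $1$, on the cohomology of all our complexes. They commute with $\mathrm{can}$, $\varphi$, $\mu$ and the differentials of the filtration, up to sign in the last case. On $H^*(N)=\F_p[u]\otimes\Lambda^*$ they are the evident multiplications.

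Since $\mu$ is termwise injective, it is injective on $H^0(N)$. So it sends $u^b$ to a unit multiple of $u^{b+q}$. The $E_1$-page for $T_1(i)$ is thus
\[
\bigoplus_{0\le b<q}u^b\Lambda^*,\qquad\text{with }u^b\Lambda^j\text{ in degree }j\text{ and filtration }b+j.
\]
The first differential preserves $b$, and the later ones increase it. Replacing $i$ by $i-1$ twists the complex by the ideal $(t)$. This changes $d_1$ by multiplication by the class $\eta\in H^1(\pi_2\MU^{\otimes(\bullet+1)})$, which acts as zero since $A$ is complex orientable. So $d_1$ is independent of $i$. It commutes with the $\delta_a$, so on $u^b\Lambda^*$ it is, up to sign, multiplication by some $\omega_b\in\Lambda^1$.

\begin{lemma}\label{lem:omega}
We have $\omega_0=0$, and $\omega_b\ne0$ for $0<b<q$. Consequently, $H^j(T_1(i))\cong\Lambda^j$ is concentrated in filtration $j$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:bpsegal} and the proof of Lemma \ref{lem:model}, the group $H^0(T_1(i))\cong H^0(U_0(i))$ is one-dimensional and is detected in filtration $0$. So $\omega_0=0$. Let $b<q$ be maximal with $\omega_b=0$. The complexes $u^{b'}\Lambda^*$ with $b'>b$ are then acyclic, so $u^b$ supports no differential. It lies in degree $0$, so it is not hit either. It thus survives to a class in $H^0(T_1(i))$ of filtration $b$, and $b=0$.
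\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
By Corollary \ref{cor:syn}, multiplication by $v$ is injective on $H^*(\Syn)$, and this group vanishes in negative weights. It is therefore free over $\F_p[v]$, with generators counted by $H^*(\Syn/v)$. We compute the latter from $\Syn/v=\fib(\mathrm{can}-\varphi\colon D^-/v\to T_1)$.

The sequence $(t,v/t)$ is regular on $D^-$, so there is a pullback description
\[
(D^-/v)(i)=N(i)\times_{(N/\mu)(i)}\Fil^iT_1(i).
\]
The map $\varphi$ factors through the first projection, and $\mathrm{can}$ through the second. The map $N(i)\to(N/\mu)(i)$ is surjective on cohomology, so the cohomology of the pullback is the pullback of the cohomology groups.

For $0<b<q$, let $Z^j_b\subset\Lambda^j$ be the kernel of $\omega_b$. By Lemma \ref{lem:omega}, it has dimension $\binom h{j-1}$. The $E_2$-page for $\Fil^iT_1(i)$ consists of the $\Lambda^j$ with $j\ge i$, and of the $u^{i-j}Z^j_{i-j}$ with $0<i-j<q$, which lie in filtration $i$. There is no room for further differentials. Recall also that $\varphi\colon H^j(N(i))\to H^j(T_1(i))\cong\Lambda^j$ is bijective for $j\le i$. We obtain the following description of $H^j((D^-/v)(i))$ and of its maps to $H^j(T_1(i))$:
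\[
\begin{array}{c|c|c|c}
 & H^j((D^-/v)(i)) & \mathrm{can} & \varphi\\ \hline
i<j & \Lambda^j & \text{bijective} & 0\\
i=j & \Lambda^j & \text{bijective} & \mathrm{can}\\
j<i<j+q & u^{i-j}Z^j_{i-j} & 0 & \text{injective}\\
j+q\le i & u^{i-j}\Lambda^j & 0 & \text{bijective}
\end{array}
\]
In the last two rows, $\mathrm{can}$ vanishes because its image has filtration $\ge i>j$. In the second row, the classes are obtained by applying the operators $\delta_a$ to the unit, on which $\mathrm{can}$ and $\varphi$ agree.

The first and last rows contribute nothing to $H^*(\Syn/v)$. The second contributes a copy of $\Lambda^j$ in weight $j$ to each of the degrees $j$ and $j+1$. The third contributes $\Lambda^j/Z^j_{i-j}$, of dimension $\binom hj$, in weight $i$ and degree $j+1$. These are the generators listed in the theorem, and there are $2^{h+2}+2^h(q-1)=2^h(q+3)$ of them.
\end{proof}

\begin{remark}
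Suppose that there is a Smith--Toda complex $V(h)$, with $\MU_*V(h)=\MU_*/I$. Smashing $X^\bullet$ with it gives spectral sequences
\[
H^j(W_n(i))\Longrightarrow V(h)_{2i-j}\TR^n(X),\qquad H^j(\Syn(i))\Longrightarrow V(h)_{2i-j}\TC(X),
\]
whose differentials raise $j$ by at least $3$. For $h=1$ and $p\ge5$ both degenerate: in the second, $H^0=\F_p[v_2]$ consists of permanent cycles. So for the Adams summand with log poles along $p$ and $v_1$, the $V(1)$-homotopy of $\TC$ is a free $\F_p[v_2]$-module of rank $2p^2+6$. Moreover, $v_2$ is pro-injective on $V(1)_a\TR^\bullet$ for all $a$, and it is a pro-isomorphism for $a\ge1$.
\end{remark}

\end{document}
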